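\documentclass{article}
\usepackage[a4paper,textwidth=15cm,textheight=21.5cm,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\sph}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\title{Classification of $\kappa$-solutions in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
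We classify the $\kappa$-solutions of the Ricci flow in every dimension. The simply connected ones with positive curvature operator correspond bijectively to the following data: a list of spheres, a symmetric matrix for each sphere, and an indecomposable positive semidefinite matrix with nonpositive off-diagonal entries. The solution is a steady soliton if the last matrix is invertible, and is compact otherwise. Every $\kappa$-solution is a finite quotient of a product of these flows, compact symmetric spaces and a Euclidean space.
\end{abstract}

\section{Introduction}

A family of metrics solves Hamilton's Ricci flow if
$$\partial_tg=-2\Ric .$$
Regions of large curvature are studied through their blow-up limits. Perelman's work on three-manifolds \cite{Per02} rests on an understanding of the following class of limits.

\begin{definition}
A \emph{$\kappa$-solution} is a complete nonflat ancient Ricci flow whose curvature operator is bounded and nonnegative, and which is $\kappa$-noncollapsed on all scales.
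\end{definition}

The three-dimensional $\kappa$-solutions were determined by Brendle \cite{Bre20} and by Brendle--Daskalopoulos--\v Se\v sum \cite{BDS21}. Their results extend to higher dimensions under uniformly positive isotropic curvature \cite{BN23,BDNS23}. Building on Li--Zhang \cite{LZ22}, Hebbar \cite{Heb26} verified this condition when the asymptotic shrinker is $\sph^{n-1}\times\R$, and pointed to the general classification as a major open problem.

Further examples are due to Lai \cite{Lai24}, Buttsworth \cite{But21} and Haslhofer \cite{Has24}; see also the solitons of Lavoyer--Peachey \cite{LP25}. For the shrinker $\sph^m\times\R^k$, Bamler--Lai \cite{BL26} showed that a linear or a quadratic mode dominates. They classified the $\kappa$-solutions in the first case. In the second they defined a matrix invariant and realized all its values. Li--Qu--Song--Wu \cite{LQSW26} then completed the classification in dimension four, using the classification of steady solitons in \cite{Den26}; see also \cite{Fan26}.

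From dimension five on, the asymptotic shrinker of an irreducible solution can have several compact factors. Each factor can carry both a quadratic and a linear mode, and the factors interact. We determine all the possibilities.

\begin{definition}
A \emph{datum} $\cD$ consists of integers $m_1,\dots,m_p\ge2$, real symmetric $k_i\times k_i$ matrices $Q_i$ with $k_i\ge0$, and a positive semidefinite $p\times p$ matrix $G$ with $G_{il}\le0$ for $i\ne l$. We require $G$ to be indecomposable, that is, not block diagonal in any ordering of the indices. Data which differ by reordering, or by orthogonal conjugation of the $Q_i$, are identified. Put
$$k=\sum k_i+\operatorname{rank}G,\qquad n=\sum m_i+k .$$
\end{definition}

\begin{theorem}\label{thm:main}
To each datum $\cD$ belongs a simply connected $n$-dimensional $\kappa$-solution $M_\cD$ with positive curvature operator. It is invariant under $\prod O(m_i+1)$, and its asymptotic shrinker is $\sph^{m_1}\times\dots\times\sph^{m_p}\times\R^k$. It is a steady gradient soliton with proper potential if $\det G>0$, and it is compact if $\det G=0$.

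Up to translation and restriction in time, every simply connected $\kappa$-solution with positive curvature operator is isometric to exactly one $M_\cD$.
\end{theorem}

We call the flows $M_\cD$ \emph{models}. The strong maximum principle reduces the general case to Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:full}
Every $\kappa$-solution is a finite quotient of a product whose factors are a Euclidean space, shrinking compact symmetric spaces, and time translates of models.
\end{theorem}

The data have the following meaning. A model is a warped product $g_B+\sum Y_ig_i$, where $g_i$ is the round metric on $\sph^{m_i}$ with $\Ric=\frac12g_i$. Near a central orbit the base looks like $V_0\oplus\dots\oplus V_p$, with $\dim V_i=k_i$ for $i\ge1$. As $t\to-\infty$, the Hessian of $Y_i$ on $V_i$ is $-\frac12(\log|t|+c\log\log|t|+c'+Q_i+o(1))^{-1}$, and the central gradient of $Y_i$ tends to a vector $b_i\in V_0$. The matrix $G$ is the Gram matrix of the $b_i$. For example, in dimension five the models are, up to scaling:
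\begin{itemize}
\item the round sphere, Perelman's solution and the Bryant soliton;
\item two families of ovals, with one and two parameters;
\item two families of steady solitons, with one and two parameters;
\item a one-parameter family on $\sph^5$ with asymptotic shrinker $\sph^2\times\sph^2\times\R$.
\end{itemize}

The main difficulty is to pass from asymptotics to an isometry. Two solutions can be compared near their asymptotic shrinker, but caps of high curvature keep entering this region from outside. We show that an almost isometry extends over these caps if their blow-up limits have a rigidity property. For steady solitons we prove this property with the harmonic map heat flow. An induction on the dimension shows that no other caps occur.

Several ideas come from earlier work. Extension over caps by a rigidity theorem is due to Bamler--Kleiner \cite{BK22}. The behavior of Lipschitz constants under the coupled harmonic map flow was exploited by Lee--Tam \cite{LT22}. The gap between the scalar curvature and twice the top Ricci eigenvalue, on which Lemma~\ref{lem:lich} rests, is used in dimension four in \cite{LQSW26}. So is the comparison of $\Ric$ with a Hessian in Section~\ref{sec:models}. The spectral analysis follows the pattern of \cite{MZ98,BL26}, with gauge modes removed step by step as in work of K.~Choi and Lai discussed in \cite[Section 1.4]{BL26}. For $p=1$ the matrix $Q_1$ plays the role of the Bamler--Lai invariant, and the ovals of Lemma~\ref{lem:oval} correspond to theirs.

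\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} contains background and a linear estimate. Section~\ref{sec:prop} treats propagation and rigidity, and Section~\ref{sec:asym} the asymptotics. The models are constructed in Section~\ref{sec:models} and compared with an arbitrary solution in Section~\ref{sec:compare}. Sections~\ref{sec:noncompact} and~\ref{sec:compact} close the induction.

\section{Preliminaries}\label{sec:prelim}

A \emph{$\kappa$-flow} is a complete Ricci flow with $\Rm\ge0$ which has bounded curvature on compact time intervals and is $\kappa$-noncollapsed on all scales. We call it \emph{eternal} if it is defined for all $t\in\R$ and has bounded curvature. It may be flat.

We write $\Box=\partial_t-\Delta$ and $\Box_L=\partial_t-\Delta_L$, where $\Delta_L$ is the Lichnerowicz Laplacian. The solution operator of $\Box_Lh=0$ is $\cS$. This equation is solved by $\Ric$, and by $\nabla^2z$ if $\Box z=0$. We put $|h|_a=\sum_{b\le a}|\nabla^bh|$, and we use interior parabolic estimates without comment. Constants may depend on $n$, $\kappa$ and the fixed flows under discussion.

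We recall the following facts about $\kappa$-flows.
\begin{enumerate}[(i)]
\item Suppose the flow exists on $[t-r^2,t]$. If $\operatorname{Vol}B_t(x,r)\ge wr^n$, then on $B_t(x,Ar)\times[t-r^2/2,t]$ the curvature and its derivatives are bounded at scale $r$ in terms of $w$ and $A$ \cite[11.6]{Per02}, \cite[Section 45]{KL08}. Such a volume bound holds if $R(x,t)\le r^{-2}$. Otherwise, rescaling at the radius where the volume ratio is half the Euclidean one would give a flat noncollapsed limit other than $\R^n$.

\item If the flow exists on $[t-r^2,t+r^2]$ and $R(x,\cdot)\le r^{-2}$ there, the estimates for the reduced distance \cite[7.2]{Per02} give
\begin{equation}\label{eq:quad}
R(y,t)\le Cr^{-2}\bigl(1+d_t(x,y)/r\bigr)^2 .
\end{equation}

\item Let $\nu=\nu_{x,t;t-\tau}$ be a conjugate heat kernel measure. It has a \emph{center} $x_\tau$ with $\int d^2(x_\tau,\cdot)\,d\nu\le C\tau$. The $1$-Wasserstein distance between two such measures is nonincreasing in $\tau$. For $1$-Lipschitz $\phi$,
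\begin{equation}\label{eq:conc}
\int e^{a\phi}d\nu\le\exp\Bigl(a\int\phi\,d\nu+a^2\tau\Bigr),\qquad
\int R\,d\nu\le\min\Bigl(R(x,t),\frac n{2\tau}\Bigr).
\end{equation}
These facts need no sign of the curvature \cite{HN14,Bam20}. If $R(o,t')\le C/(t-t')$ for $t'<t$, they combine with \cite[8.3]{Per02} to give
\begin{equation}\label{eq:drift}
\int d_{t-\tau}(o,\cdot)\,d\nu\le d_t(o,x)+C\sqrt\tau .
\end{equation}

\item A $\kappa$-solution has finite fundamental group \cite{Bam21}. Its universal cover is a product of a Euclidean space, compact symmetric spaces and solutions with $\Rm>0$. This follows from the strong maximum principle \cite{Ham86} and Berger's theorem, since K\"ahler factors are symmetric by \cite[Theorem 1.1]{Li20}. A factor with $\Rm>0$ is diffeomorphic to $\R^n$ or $\sph^n$, by the soul theorem and \cite{BW08}. An eternal flow has no compact factor, so it is diffeomorphic to $\R^n$.

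\item Blow-downs of a $\kappa$-solution at centers converge smoothly to shrinkers \cite[11.2]{Per02}, \cite{CMZ21}. By \cite{MW17} these have the form $\Sigma/\Gamma$, where $\Gamma$ is finite and
$$\Sigma=N_1\times\dots\times N_p\times\R^k,\qquad\bar g(t)=|t|\sum g_i+dx^2 .$$
The $N_i$ are simply connected irreducible symmetric spaces with $\Ric=\frac12g_i$. Only finitely many such quotients are $\kappa$-noncollapsed, and the set of limits is connected, so the limit is unique.
\end{enumerate}

On $\Sigma$, rescaled worldlines approach $\{x=0\}$ backward in time. So the worldline $o$ through a sufficiently early center stays within $C\sqrt{|t|}$ of the centers, and $R(o,t)\le C/|t|$. We call $o$ a \emph{base worldline}.

The operator $\cS$ preserves nonnegativity and maps $g(0)$ to $g+2t\Ric$. Hence
\begin{equation}\label{eq:sup}
|\cS h|\le C(1+tR)\sup|h| .
\end{equation}
The next lemma localizes this bound.

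\begin{lemma}\label{lem:lich}
There are $q,C<\infty$, depending only on $n$ and $\kappa$, such that on a $\kappa$-flow defined on $[-s,t]$, with $0<s\le t$,
$$|\cS h|(x,t)\le C\bigl(t/s+tR(x,t)\bigr)^C\,\|h\|_{L^q(\nu_{x,t;0})} .$$
\end{lemma}

\begin{proof}
Scale the final time to $1$. Let $\lambda_+$ be the top Ricci eigenvalue. Then $2\lambda_+\le R$, and the operator norm of a solution satisfies $\Box|h|\le2\lambda_+|h|$. Put $\tilde R=R+(t+s)^{-1}$. We claim that for some $\theta>0$
\begin{equation}\label{eq:gap}
2\lambda_+\le(1-\tfrac32\theta)R+\theta\,\frac{\Box\tilde R^2}{\tilde R^2}+\frac C{t+s}.
\end{equation}
By (i), $\Box\tilde R^2\ge-C\tilde R^3$. This gives \eqref{eq:gap}, for small $\theta$, where $(t+s)R$ is bounded or $2\lambda_+\le(1-c)R$.

Now take points with $(t+s)R\to\infty$ and $2\lambda_+/R\to1$, and pass to an ancient limit. At the limit point the image of $\Rm$ is a Lie subalgebra of $e\wedge\R^n$, where $e$ is a top eigenvector. So it is one-dimensional, and the limit is locally a surface times a flat factor. The surface is noncollapsed, hence round \cite[11.3]{Per02}. There $\Box R^2=2R^3$. This proves \eqref{eq:gap}.

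Let $y$ be a center of $\nu_{x,1;0}$. Solve $\Box u=Ru$ with $u_0=(1+d_0(y,\cdot))^{-n-1}$, and $\Box w=0$ with $w_0=(|h|/u_0)^{2/\theta}$. Geometric means are concave, so \eqref{eq:gap} and the maximum principle give
$$|\cS h|\le\Bigl(\frac{t+s}s\Bigr)^Cu^{1-3\theta/2}\,\tilde R^{2\theta}\,w^{\theta/2}.$$
The integral of $u$ is nonincreasing and initially bounded. By (i) and the mean value inequality, $u(x,1)\le C\tilde R^{n/2}$. Finally $w(x,1)^{\theta/2}\le C\|h\|_{L^{4/\theta}(\nu)}$, by H\"older's inequality and \eqref{eq:conc}.
\end{proof}

\section{Propagation of almost isometries}\label{sec:prop}

The domains of our maps are quotients $D/\Gamma$ of $\kappa$-flows by finite isometry groups, which need not act freely. We work equivariantly on $D$. An \emph{embedding} of a region of $D/\Gamma$ is an invariant local diffeomorphism which is injective on the quotient. For a map $F$ into a flow $(M,g')$ we write $h=F^*g'-g$. The \emph{defect} of a family $F_t$ is $|h|_2+|\partial_tF|$.

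\begin{definition}\label{def:rigid}
Let $X$ be eternal, and let $o_t$ be centers of one of its conjugate heat kernels. A \emph{marking} of $X/\Gamma$ is a family of embeddings $F_t$ of $B_t(o_t,c|t|)$ into an eternal flow $X'$, for $t\ll0$, with defect at most $\exp(-|t|^c)$ for some $c>0$. We call $X/\Gamma$ \emph{rigid} if, whenever a marking is given, $\Gamma$ is trivial and there is an isometry of flows $I:X\to X'$ such that for some $c'>0$ and all $t\ll0$
$$d(F_t,I)\le\exp(-c'\log^3|t|)\quad\text{on }B_t(o_t,1).$$
\end{definition}

We prove Theorem~\ref{thm:main} together with the statement that every eternal quotient is rigid. \emph{From now on both are assumed in dimensions less than $n$.} In dimension zero there is nothing to prove.

\begin{lemma}\label{lem:jacobi}
Let $X$ be complete, with bounded geometry and nonnegative sectional curvature, and let $\rho\ge2$. Suppose that $F:B(x,2\rho)\to X$ has $|h|_2\le\epsilon$ and moves the points of $B(x,1)$ by at most $\epsilon$. If $\epsilon\le\rho^{-4C}$, then $F$ moves the points of $B(x,\rho)$ by at most $\rho^C\epsilon$.
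\end{lemma}

\begin{proof}
Along a minimizing geodesic from $x$, the displacement $Z$ solves the Jacobi equation with error $O(\epsilon+|Z|^2+|Z'|^2)$. Consider a segment of length $s$ at distance at least $s$ from both ends. Second variation gives $\int\Ric\le C/s$ on it, so there the Jacobi propagator is bounded in the norm $|Z|+s|Z'|$. The geodesic consists of $O(\log\rho)$ such segments and two of bounded length.
\end{proof}

The Ricci--DeTurck equation with background $g(t)$ has the form $\Box_Lh=\mathcal Q(h)$, where
$$|\mathcal Q(h)|\le C(|h||\nabla^2h|+|\nabla h|^2+R|h|^2).$$
We use it in two ways.

The first is the \emph{local construction}. Suppose $F$ embeds a region $U$ with $|h|_4$ small, and both flows have bounded geometry there for a time $\Delta$. Cut off $h$ near $\partial U$, solve the equation, and compose $F$ with the DeTurck diffeomorphisms. The resulting metrics $F_t^*g'$ agree with the solution up to $C_\Delta e^{-d(\cdot,\partial U)}$. Indeed, before the diffeomorphisms are applied we have two Ricci flows with the same initial data away from $\partial U$. The energy estimate of \cite{Kot14}, with an exponential weight, bounds their difference.

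The second concerns long intervals. Let the flow exist on $[-1,T]$ with $T\ge2$, and let $R\le1$ near the support of a cutoff $\chi$. Suppose $|h_0|_4\le\delta\le T^{-C'}$ with $C'$ large. Duhamel's formula and Lemma~\ref{lem:lich} show that $\Box_Lh=\chi\mathcal Q(h)$ has a solution on $[0,T]$, and that on the support of $\chi$
\begin{equation}\label{eq:duh}
|h|\le T^C\delta,\qquad|h-\bar h-\cS(h_0-\bar h_0)|\le T^C\delta\sup|h_0-\bar h_0|_4 .
\end{equation}
Here $\bar h$ is any other such solution, for instance $0$. The next proposition shows that $g+h$ continues to describe the target.

\begin{proposition}\label{prop:prop}
Consider a sequence of pairs of $\kappa$-flows $D/\Gamma$ and $M$ on $[-L,T+L]$, with $|\Gamma|$ bounded and $L\to\infty$. Let $\zeta_t$, $0\le t\le T$, be $1$-Lipschitz functions on $D/\Gamma$ with compact sublevel sets, and let $U=\{\zeta\le L\}$. Assume the following, with fixed $c_0,C_0>0$.
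\begin{enumerate}[(a)]
\item On $U$ we have $|\zeta_t-\zeta_s|\le C_0(1+|t-s|)$ and
$$\int\zeta_{t-\tau}\,d\nu_{x,t;t-\tau}\le\zeta_t(x)-c_0\tau+C_0\sqrt\tau .$$
\item The scalar curvatures are at most $1$ on spacetime neighborhoods, of size tending to infinity, of $U$ and of the images of the maps below, as long as these are defined.
\item There is a Ricci--DeTurck solution $\tilde g$ on $U$, with DeTurck field $W$, such that $|\tilde g-g|_3\to0$ and $\tilde g(0)=F_0^*g'(0)$ for an embedding $F_0$.
\item Every pointed limit of $D/\Gamma$ at points where $\zeta$ is bounded above is rigid.
\end{enumerate}
Then there is $\mu>0$ such that, far out in the sequence, $F_0$ continues to embeddings $F_t$ of $\{\zeta_t<0\}$ with
$$|F_t^*g'-\tilde g|_3+|\partial_tF-dF(W)|\le e^{\mu\zeta}.$$
\end{proposition}

\begin{proof}
Put $\mu=c_0/10q$. We choose $\Delta$ large, then $\eta$ small, then $H$ large, all independent of the index. Let $e=F^*g'-\tilde g$. At each time in $\Delta\mathbb N$ we shall arrange that
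\begin{equation}\label{eq:ind}
F\text{ embeds }\{\zeta\le H\},\qquad|e|_4\le\eta\min(1,e^{\mu\zeta}).
\end{equation}
This holds at time $0$. Given \eqref{eq:ind}, apply the local construction for time $\Delta$. On $\{\zeta\le H/2\}$, the tensor $e$ differs from the linear evolution of its cutoff by at most $C_\Delta(\eta^2e^{\mu\zeta}+e^{\zeta-H})$. By Lemma~\ref{lem:lich}, \eqref{eq:conc} and (a), after time $\sigma\le\Delta$ we have
\begin{equation}\label{eq:gain}
|e|_3+|\partial_tF-dF(W)|\le\eta\Delta^Ce^{\mu(\zeta-c_0\sigma/2)} .
\end{equation}
For $\sigma=\Delta$ this recovers \eqref{eq:ind} on $\{\zeta\le2\}$, with a factor $e^{-c\Delta}$ to spare. It remains to extend $F$ to $\{\zeta\le H\}$ without changing it on $\{\zeta<0\}$. Suppose that along a subsequence this is first impossible at time $t$.

Take points $x$ with $\zeta_t(x)\le H$. By (a), the ball $B_{t-\tau}(x_\tau,c\tau)$ lies in $\{\zeta\le-c\tau\}$ for $\tau\ge\tau_0(H)$. So the maps converge to a marking of the limit at $(x,t)$. (If $t$ stays bounded, put $F=F_0$ at negative times. The limit of $F_0$ is an isometry of flows by \cite{Kot10}.) By (d) we obtain an isometry $I$.

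\begin{claim}\label{cl:chain}
The isometry $I$ is unique. In the limit, $d(F,I)\le e^{-c\tau}$ on $B_{t-\tau}(x_\tau,1)$ for $\tau\ge\tau_0$. If $\zeta_t(x)\le2$, then $d(F_t,I)\le\eta e^{-c\Delta}$ on $B_t(x,1)$.
\end{claim}

\begin{proof}
Suppose $\zeta_t(x)\le2$. By \eqref{eq:gain}, the defect on $B_{t-\tau}(x_\tau,c\rho)$ is at most $\eta e^{-c\rho}$, where $\rho=\Delta+\tau$. Choose times $\tau_i$ with $\rho_i=(1+c')^i\Delta$, where $c'\ll c$. Let $\epsilon_i$ be the supremum of $d(F,I)$ on $B_{t-\tau_i}(x_{\tau_i},1)$. At time $t-\tau_{i+1}$ this ball lies within $c\rho_{i+1}/4$ of $x_{\tau_{i+1}}$. Distances in the target decrease in time, so Lemma~\ref{lem:jacobi} gives
$$\epsilon_i\le\rho_i^C\bigl(\epsilon_{i+1}+\eta e^{-c\rho_i}\bigr).$$
Now $\prod_{l\le i}\rho_l^C\le\exp(C\log^2\rho_i)$, whereas $\epsilon_i\le\exp(-c\log^3\rho_i)$ for large $i$. Iteration yields $\epsilon_0\le\eta e^{-c\Delta}$. The second assertion follows by stopping at $\tau\ge\tau_0$. Uniqueness follows by taking a second isometry in place of $F$.
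\end{proof}

Thus, far out in the sequence, every $x\in\{\zeta_t\le H\}$ has an almost isometry $I_x$ of the flows on a parabolic ball of size tending to infinity. It satisfies the bounds of the claim up to $o(1)$. By uniqueness, $I_x$ and $I_y$ are $o(1)$-close whenever $d_t(x,y)$ is bounded. Patch these maps by a partition of unity and centers of mass, and interpolate with $F_t$ on $\{0\le\zeta\le2\}$. The new map satisfies the inequality in \eqref{eq:ind}.

It is also injective. Suppose $x$ and $y$ have the same image. Then $I_x$ and $I_y$ send $x_\tau$ and $y_\tau$ to within $C\sqrt\tau$ of a common center. For fixed large $\tau$, the injectivity of $F_{t-\tau}$ bounds $d(x_\tau,y_\tau)$, and hence $d_t(x,y)$. On a ball containing both points the new map is $C^1$-close to a single isometry, so $x=y$. This contradicts the choice of $t$.
\end{proof}

\begin{proposition}\label{prop:rigid}
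An $n$-dimensional eternal quotient $X/\Gamma$ is rigid in each of the following cases.
\begin{enumerate}[(a)]
\item The quotient splits off a line.
\item $X=X_1\times\R^l$, where $X_1$ is either a point, or a steady soliton with $\Ric=\nabla^2f>0$ and $f$ proper which has a base worldline $o$ with
\begin{equation}\label{eq:log}
R\le C|t|^{-1}\log^2|t|\quad\text{on }B_t\bigl(o,\sqrt{|t|}\log^2|t|\bigr),\qquad t\ll0 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ be a marking with target $X'$. We call a quantity \emph{tiny} if it is $O(\exp(-|t|^c))$ for some $c>0$.

\smallskip\noindent\textbf{Step 1. Lines.}
Cut off the conjugate heat kernel of $X/\Gamma$ and push it forward. The result solves the conjugate heat equation of $X'$ with tiny $L^1$ error. By concentration, $F_t(o_t)$ therefore stays within $C\sqrt{|t|}$ of the centers of $X'$.

In case (a), let $y$ be the coordinate of the line. Evolve a cutoff of $y\circ F_{-T}^{-1}$ by the heat equation, and let $T\to\infty$. By Duhamel's formula and \eqref{eq:conc} there is a limit $y'$, and $y'\circ F_t-y$ is tiny on $B_t(o_t,c'|t|)$. Lemma~\ref{lem:lich} gives $\nabla^2y'=0$. So $X'$ splits, and $F$ induces a marking in dimension $n-1$. The inductive hypothesis proves (a).

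\smallskip\noindent\textbf{Step 2. Extension to the end.}
In case (b) we may assume that the quotient does not split. If $X_1$ is a point, then $\Gamma$ is nontrivial and has a fixed point in the marked ball, so there is no marking. Otherwise normalize $R+|\nabla f|^2=1$ and $\min f=0$. The function $z=f+t$ solves the heat equation, and $f(o,t)=|t|+O(\sqrt{|t|})$. Let $y\in\R^l$ be centered at a fixed point of $\Gamma$. On $[-T,0]$ put
$$\zeta_t=\max\Bigl(d_t(o,\cdot)+\tfrac c4(t-T),\ s_0-\tfrac12(f+|y|)\Bigr).$$
We apply Proposition~\ref{prop:prop} with $s_0\to\infty$ and $T\gg s_0$. Hypothesis (a) follows from \eqref{eq:conc}, \eqref{eq:drift} and $\Box(f+|y|)\le-1$. Hypothesis (b) holds after a fixed rescaling, and (c) follows from \eqref{eq:duh}. The limits in (d) are taken at spatial infinity. They split by Toponogov's theorem, so they are rigid by Step 1.

Fix a large $s_0$ and let $T\to\infty$. We obtain embeddings of $\{f+|y|>2s_0\}$ for all $t\le0$, with defect at most $Ce^{-c(f+|y|)}$. Near $o$ their distance from the marking is tiny, since both families have tiny velocity. We call the new family $F$.

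Each $F_t$ identifies the end of $X/\Gamma$ with the end of $X'\cong\R^n$. As $n\ge3$, this end is simply connected. Hence $\Gamma$ is trivial, and so $l=0$.

Apply the argument of Step 1 to $z$ and $\nabla^2z-\Ric$. It gives a solution $z'=f'+t$ of the heat equation on $X'$ with $\nabla^2f'=\Ric'$. The function $w=f'\circ F-f$ is tiny near $o$, and $|\nabla^2w|\le Ce^{-cf}$. The level set of $f$ through $o$ is connected, and has bounded geometry and polynomial volume. So its intrinsic diameter is at most $|t|^C$. Integrating along it and along gradient lines gives
\begin{equation}\label{eq:w}
|\nabla w|+\frac{|w|}{1+f}\le Ce^{-cf}+|t|^{-10},\qquad t\ll0 .
\end{equation}
Thus $f'$ is proper, $\Ric'>0$ and $R'+|\nabla f'|^2=1$. We must still compare the compact cores.

\smallskip\noindent\textbf{Step 3. A distance nonincreasing map.}
At time $-4T$, extend $F$ smoothly over the core to a map $\hat F:X\to X'$. The target is contractible, and modulo the soliton flows the boundary values lie in a compact family. So the Lipschitz constant of $\hat F$ can be taken independent of $T$.

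Let $\phi_\sigma$ be the flow of $-\nabla f'$. It is distance nonincreasing, and it contracts exponentially near the minimum of $f'$. Choose $\sigma=\sigma(f)$ equal to $C\log T$ for $f\le T$ and to $0$ for $f\ge2T$, with $|\sigma'|\le CT^{-1}\log T$. Put $\Phi=\phi_{\sigma}\circ\hat F$ and $\eta=T^{-9/10}$. Then
\begin{equation}\label{eq:init}
\Phi^*g'\le\check g:=(1+T^{-9})g+\eta\,dz^2 .
\end{equation}
Where $f\ge C'\log T$, this follows from \eqref{eq:w} and $d\Phi=d\phi_\sigma(dF-\nabla f'\otimes d\sigma)$. On the remaining region $\Phi$ is a contraction if $C\gg C'$.

\begin{claim}\label{cl:pert}
Let $\varrho=R+T^{-1}$. For large $T$, the Ricci--DeTurck flow starting from $\check g$ exists on $[-4T,0]$, and $e=\check g-g-\eta\,dz^2$ satisfies $|e|\le T^{-1/2}\varrho$.
\end{claim}

\begin{proof}
On a steady soliton, $\Rm(\cdot,\nabla f,\cdot,\nabla f)$ is a combination of $\nabla^2\Rm$ and $\Rm*\Rm$. So $|\Box_L(dz^2)|\le CR^2$ by (i). While the asserted bound holds, local estimates at scale $\varrho^{-1/2}$ give
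$$|\Box_Le|\le C\eta R^2+C\varrho(\eta+T^{-1/2}\varrho)^2\le C(\eta\varrho^2+\eta^2\varrho).$$
Fix $(x,t)$ and put $r^{-2}=\min(\varrho(x,t),1/\tau)$. By \eqref{eq:quad} and \eqref{eq:conc}, we have $\varrho\le T^{1/100}r^{-2}$ outside a set of $\nu_{x,t;t-\tau}$-measure $\exp(-T^c)$. Use Lemma~\ref{lem:lich} on this set and \eqref{eq:sup} on its complement. After time $\tau$, tensors bounded by $\varrho$ and $\varrho^2$ thus evolve to tensors bounded by $CT^{1/50}\varrho$ and $CT^{1/50}\varrho/(1+\tau)$, respectively. Hence
$$|e|\le CT^{1/50}(\eta\log T+\eta^2T)\varrho\le T^{-3/4}\varrho ,$$
and the claim follows by continuity.
\end{proof}

Evolve $\Phi$ by the harmonic map heat flow from $\check g(t)$ to $g'(t)$, written in the DeTurck gauge. Let $\check\Box$ be the heat operator of $\check g$, and let $\lambda_1\ge\lambda_2\ge\dots$ be the singular values of $d\Phi$. The curvature of the domain cancels in the Bochner formula, which gives
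$$\check\Box\lambda_1^2\le2\lambda_1^2\sum_aK'_{1a}(\lambda_a^2-1).$$
The sectional curvatures $K'_{1a}$ are nonnegative. So $\lambda_1\le1$ is preserved, the flow exists up to time $0$, and
\begin{equation}\label{eq:super}
\check\Box(z'\circ\Phi)=R'\circ\Phi-\tr\Phi^*\Ric'\ge0 .
\end{equation}

By the claim, $|\check\Box z|\le C(\eta R+T^{-1/2}\varrho R)$ and $\check R=R+o(\varrho)$. The integral of $|\check\Box z|$ over spacetime against a conjugate heat kernel of $\check g$ is therefore $o(1)$. For the first term this follows from \eqref{eq:conc}, and for the second from $\check\Box\check R=2|\check\Ric|^2$.

Initially $z'\circ\Phi\ge z-C\log T\cdot1_{\{z\le-2T\}}-T^{-9}(1+f)$. At times $t\ge-T$ we have $z\ge-T$, so kernels based there give the set $\{z\le-2T\}$ exponentially small mass. We conclude that
\begin{equation}\label{eq:ff}
f'\circ\Phi\ge(1-o(1))f-o(1)\qquad\text{for }-T\le t\le0 .
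\end{equation}
At all times $f'\circ\Phi\ge f/2-C\log T$. So $\Phi$ is properly homotopic to $\hat F$, has degree $\pm1$, and is onto. Now \eqref{eq:ff} gives $\min f'\ge\min f$. We have not yet used \eqref{eq:log}, so we may exchange $X$ and $X'$. Thus the minima are equal.

By \eqref{eq:ff}, preimages of the tip of $X'$ at time $0$ stay bounded. As $T\to\infty$, the maps therefore subconverge to an ancient distance nonincreasing harmonic map flow $I$. It satisfies $z'\circ I\ge z$, with equality at a point of time $0$. The strong maximum principle forces equality in \eqref{eq:super}. Since $\Ric'>0$, every $I_t$ is an isometry, and so $I_t$ does not depend on $t$.

\smallskip\noindent\textbf{Step 4. The isometry is close to the marking.}
Work on the balls in \eqref{eq:log}, on which $\Phi=F$ at time $-4T$. On $[t,t/2]$ let $K=C|t|^{-1}\log^2|t|$ and $u=\chi(Kd^2(\Phi,F))$. Here $\chi$ is nondecreasing, equal to the identity near $0$, and constant beyond a small value. Both maps are Lipschitz, and $\nabla^2d^2\ge-CKd^2$ near the diagonal. Hence $\check\Box u\le CKu+Ce^{-c|t|}$.

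Let $U(t)$ be the supremum of $u$ on the ball at time $t$. The influence of the boundary on the next ball has Gaussian decay, so
$$U(t/2)\le e^{C\log^2|t|}\bigl(U(t)+e^{-c\log^4|t|}\bigr).$$
Iteration gives $U(t)\le e^{-c'\log^4|t|}$ for $t\ll0$, uniformly in $T$. So $I$ is as required.
\end{proof}

We call a quotient $D/\Gamma$ \emph{tame} if all eternal pointed limits of its rescalings are rigid. By Proposition~\ref{prop:rigid}, flat limits always are.

\section{Asymptotics}\label{sec:asym}

Fix $\Sigma/\Gamma$ and a large $\Lambda\ge10^{12}$, and put $\ell=\log\Lambda$ and $t_j=-\Lambda^j$. At \emph{level} $j$ we use the metric $|t_j|^{-1}g(t_j)$, so time runs from level $j$ to level $j-1$. Let $r$ be the distance from the base worldline, or from its orbit if the flow is symmetric, and put
$$\|h\|=\sup e^{-\sqrt r}|h|_4 .$$
A \emph{comparison of size $\delta$} is an embedding of $\{\sqrt r\le\frac1{10}\log\delta^{-1}\}\subset D/\Gamma$ with $\|h\|\le\delta$. We tacitly cut off $h$ near the boundary. An estimate holds \emph{strongly} if it holds on $\{\sqrt r\le10\log\delta^{-1}\}$, with the weight $e^{-\sqrt r/100}$ and any fixed number of derivatives. An error is \emph{negligible} if it is $O(\delta^a)$ for every $a$.

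\begin{lemma}\label{lem:step}
Let $D$ and $M$ be $\kappa$-flows on $[2t_j,t_{j-1}/2]$, with $D$ close to $\Sigma$ near its base worldline. Let $F$ be a comparison of small size $\delta$ at level $j$, and let $\rho$ be the radius of its domain. Assume that $D/\Gamma$ is tame, or that $R=o(\rho^2)$ on this ball.

Then $F$ continues to level $j-1$, and $h$ solves the Ricci--DeTurck equation up to negligible errors. At level $j-1$ we have strongly
$$\cS h=O(\delta),\qquad h^+=\cS h+O(\delta^{7/4}).$$
For two such comparisons, $h^+-\bar h^+=\cS(h-\bar h)+O(\delta^{3/4}\|h-\bar h\|)$, up to a negligible error.
\end{lemma}

\begin{proof}
By pseudolocality and uniqueness, $M$ stays close to $\Sigma/\Gamma$ near $F(o)$. By \eqref{eq:quad}, both curvatures are at most $K=C\rho^2$ on the balls of radius $10\rho$ about $o$ and $F(o)$. Rescale by $K$. Since $\sup|h|\le\delta^{9/10}$, we can apply \eqref{eq:duh}. Next apply Proposition~\ref{prop:prop} with
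$$\zeta_t=\sqrt K\bigl(d_t(o,\cdot)-\tfrac\rho2+\tfrac\rho{10}(t+1)\bigr),\qquad-1\le t\le-\Lambda^{-1}.$$
Hypothesis (a) follows from \eqref{eq:drift}, and the images stay in the ball of radius $2\rho$. On $B_t(o,\rho/4)$ the error is $e^{-c\rho^2}$.

Lemma~\ref{lem:lich}, \eqref{eq:conc} and \eqref{eq:drift} give $|\cS h|\le C\delta(1+r)^Ce^{\sqrt r}$. Passing to level $j-1$ multiplies $r$ by $\sqrt\Lambda$, which yields the strong estimates. The factors $\rho^C$ in \eqref{eq:duh} are powers of $\log\delta^{-1}$, and are absorbed in the exponents.
\end{proof}

For $D=\Sigma$ the local construction suffices. Then $M$ need not exist before $t_j$, the step is continuous in the data, and $h^+$ has a Taylor expansion in $h$ with remainder $O(\delta^4)$.

The rescaled linear equation on $\Sigma$ is generated by $\cL=\Delta-\frac12x\cdot\nabla+2\Rm$. The span of its eigentensors with eigenvalue $\lambda\ge0$ splits orthogonally, for the Gaussian measure, as $E\oplus E'$. Here $E$ consists of tensors with vanishing weighted divergence, and $E'$ of Lie derivatives. Let $\Pi$ be the projection onto $E$. The propagator is compact in the norm $\|\cdot\|$. We choose $\Lambda$ so large that one step has norm at most $\frac14$ on the complement of $E\oplus E'$.

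Outside the blocks $\operatorname{Sym}^2T^*N_i$ the curvature term vanishes, and the only modes with $\lambda\ge0$ are the constant tensors on $\R^k$. They lie in $E'$. So each $e\in E$ is a sum of blocks $e_i$ which are divergence-free along $N_i$. Let $\cL_i$ be the part of $\cL$ acting along $N_i$, and separate variables.
\begin{itemize}
\item On $N_i$ the top eigenvalue is $1$, attained only by multiples of $g_i$. On a sphere no other divergence-free tensor has a nonnegative eigenvalue.
\item A nonconstant eigenfunction on another factor lowers $\lambda$ by more than $\frac12$.
\item A Hermite polynomial of degree $d$ in $x$ lowers $\lambda$ by $d/2$.
\end{itemize}
We call $\sum u_i(x)g_i\in E$ \emph{standard} if $u_i$ is constant whenever $N_i$ is not a sphere.

\begin{lemma}\label{lem:standard}
Let $M$ be simply connected with $\Rm>0$. Suppose that $D$ splits off the nonspherical $N_i$. Consider comparisons at levels $j\to\infty$ with $h/\delta\to e\in E$, where $\delta\to0$ and $\cL e=\lambda e$. If $\lambda<\frac12$, assume also that different $N_i$ lie in different Riemannian factors of $D$. Then $e$ is standard.
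\end{lemma}

\begin{proof}
We first show that $e_i$ is constant along $N_l$ for $l\ne i$. This is automatic if $\lambda\ge\frac12$. Otherwise, for $X\in TN_i$ and $Y\in TN_l$, the linearized mixed curvature gives
$$\nabla^2_{Y,Y}e_i(X,X)+\nabla^2_{X,X}e_l(Y,Y)\le0 .$$
The left side has mean zero over the unit tangent bundles, so it vanishes. Tracing over $Y$ shows that $\Delta_{N_l}e_i$ is a Hessian on $N_i$. It is also divergence-free, hence zero.

Now let $N_i$ be nonspherical. Write $e_i=u(x)g_i+e'$, with $e'$ orthogonal to $g_i$ on each fiber. The fiber $N_i$ over $x$ has second fundamental form $-\frac\delta2(\nabla_xe_i+o(1))$ in $M$. If $u\ne0$, then $e'$ has smaller degree than $u$. If $u$ were nonconstant, the Gauss equation at a suitable large $x$ would give $N_i$ a metric with $\Rm>0$. This is impossible by \cite{BW08}.

It remains to exclude the case $u=0$, $e'\ne0$. Let $x\to\infty$ slowly, in a direction in which the top coefficient $e^0$ of $e'$ is nonzero. The Gauss equation gives metrics $g_i+\epsilon(e^0+o(1))$ on $N_i$ with $\epsilon\to0$ and $\Rm\ge-o(\epsilon^2)$. By the Bochner formula, their harmonic forms are parallel to first order in $\epsilon$. Let $\mathfrak s\subset\mathfrak{so}(TN_i)$ be the stabilizer of all parallel forms of $g_i$. After a change of frame, the first variation of the connection takes values in $\mathfrak s$.

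We claim that $\mathfrak s$ is not transitive on the unit sphere. The transitive algebras which carry a curvature tensor with $\Ric\ne0$ are $\mathfrak{so}$, $\mathfrak u$, $\mathfrak{sp}\oplus\mathfrak{sp}(1)$ and $\mathfrak{spin}(9)$. In each case the rational cohomology of $N_i$ would have one generator. The nonspherical symmetric spaces with this property are the projective spaces, $G_2/SO(4)$, the odd complex quadrics and $SU(3)/SO(3)$; see the homogeneous list in \cite[Theorem A]{KZ04}. The first two types have a nonzero Pontryagin class, and the last two are not spin. But a neighborhood of $N_i$ in $\Sigma$ immerses into $\R^n$ or $\sph^n$, so $N_i$ is stably parallelizable. This proves the claim.

Simons' theorem \cite{Sim62} says that an irreducible nontransitive holonomy system is symmetric. So $\mathfrak s$ is the holonomy algebra of $N_i$, and every curvature tensor with values in $\mathfrak s$ is a multiple of that of $N_i$. In particular this holds for the variation of the curvature. The factor is constant by the second Bianchi identity. After a rescaling, the variation of the coframe and connection is thus an infinitesimal flat deformation of the Cartan connection of $N_i$. It is trivial, since $N_i$ is simply connected. So $e^0$ is a multiple of $g_i$ plus a Lie derivative. It is orthogonal to both, a contradiction.
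\end{proof}

We need one more consequence of $\Rm\ge0$. Suppose a fiber $N=\prod N_i$ in $M$ has induced metric $\sum c_ig_i+e$, with constants $c_i$ near $1$. The sum of its mixed curvature components between $N_i$ and $N_l$ is a divergence to first order in $e$. The Gauss equation therefore gives
\begin{equation}\label{eq:mixed}
\int_N\bigl(\langle\mathbf H_i,\mathbf H_l\rangle-|\mathrm{II}_{il}|^2\bigr)\le C\sup|e|_2^2,\qquad i\ne l .
\end{equation}
Here $\mathbf H_i$ is the trace of the second fundamental form over $N_i$, and $\mathrm{II}_{il}$ is its mixed block.

\begin{lemma}\label{lem:slice}
Let $F,F'$ be comparisons of size $\epsilon$ from $\Sigma/\Gamma$ to the same time slice, with centers at bounded distance. Then $F'^{-1}F$ is close to an isometry $I$, and $\Pi h=\Pi I^*h'+O(\epsilon^{7/4})$.
\end{lemma}

\begin{proof}
Lift $F'^{-1}F$ to $\Sigma$. Its differential at the center preserves the curvature tensor up to $O(\epsilon)$. As $\Sigma$ is symmetric, it is $O(\epsilon)$-close to the differential of an isometry $I$. By Lemma~\ref{lem:jacobi}, the two maps differ by $O(\epsilon^{8/9})$ on a ball of comparable radius. So $h-I^*h'$ is a Lie derivative up to $O(\epsilon^{7/4})$, and $\Pi$ annihilates Lie derivatives.
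\end{proof}

For a symmetric matrix $A$ put $u[A]=-\frac14(A(x,x)-2\tr A)$. Consider the background $\bar g+\sum u[A_l]g_l$, moving in the DeTurck gauge, and regard tensors as endomorphisms. The warped product formulas show that the first-order change of $\cL$ on the blocks $\operatorname{Sym}^2T^*N_i$ is
\begin{equation}\label{eq:first}
-\sum_lu[A_l]\,\cL_l ,
\end{equation}
up to terms with values in the other blocks. Indeed, the metric of $N_l$ is scaled by $1+u[A_l]$, and the DeTurck field cancels the drift in $x$.

Suppose $A_l=0$ on the nonspherical factors, and compress \eqref{eq:first} to an eigenspace in $E$. On $u\,g_i$ it acts as the projection of $u\mapsto A_ix\cdot\nabla u$. On the remaining separated modes it vanishes. For if $\cL_le\ne0$ for such a mode and a sphere $N_l$, then $e$ does not depend on $x$, and $u[A_l]e$ lies in another eigenspace.

A \emph{run} from $\Sigma$ is a sequence of comparisons produced by Lemma~\ref{lem:step}, with two normalizations after each step. We remove the $E'$-component by a small diffeomorphism from a fixed finite-dimensional family. We also translate in $(\R^k)^\Gamma$, so that the base worldline of $M$ has no coordinate in these directions.

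\begin{proposition}\label{prop:Q}
Let $M$ be a simply connected $\kappa$-solution with $\Rm>0$. There are mutually orthogonal subspaces $V_i\subset\R^k$, with projections $\pi_i$, and a run at all levels $j\ge j_0$, such that
\begin{equation}\label{eq:lead}
h_j=\frac1{\ell j}\sum u[\pi_i]g_i+O(j^{-2}\log j).
\end{equation}
We have $V_i=0$ unless $N_i$ is a sphere. Moreover, there are symmetric endomorphisms $Q_i$ of $V_i$ such that $(V_i,Q_i)$ determine $h_j$ up to $o(j^{-2})$.
\end{proposition}

\begin{proof}
Let $s_j$ bound the norm of $h_j-\Pi h_j$, and put $\epsilon_j=\|\Pi h_j\|+s_j$. We may take $s_{j-1}=\frac12s_j+C\epsilon_j^2$. Since $M$ converges to $\Sigma/\Gamma$, Lemma~\ref{lem:slice} gives $\|\Pi h_j\|\le C\epsilon_j^{7/4}+o(1)$. It also shows that the base worldline stays near $x=0$. So a run started at a large level $J$ stays small down to a fixed level $j_0$. Letting $J\to\infty$, we obtain an infinite run with $\epsilon_j\to0$.

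We apply the Merle--Zaag lemma \cite{MZ98} in discrete form. Either $\epsilon_j$ decays exponentially, and we take all $V_i=0$, or the neutral part dominates. In the second case the other parts are $O(\epsilon_j^2)$, as one sees by summing the stable part forward and the unstable part backward. By Lemma~\ref{lem:standard} the neutral part is $\sum u[A_{i,j}]g_i+n_j$, with a nonstandard part $n_j=o(\epsilon_j)$. The sign of the curvatures between $N_i$ and $\R^k$ gives $A_{i,j}\ge-o(\epsilon_j)$.

For the metric $(1+u)g_i$ on a fiber, the quadratic term of the Ricci--DeTurck equation is $-|\nabla u|^2$. For $u=u[A]$ its neutral part is $u[A^2]$. By \eqref{eq:first} there are no cross terms with $n_j$. So
$$A_{i,j-1}=A_{i,j}+\ell A_{i,j}^2+O(|n_j|^2+\epsilon_j^3),\qquad n_{j-1}=n_j+O(|n_j|^2+\epsilon_j^3).$$
The equation for the largest eigenvalue gives $\epsilon_j\asymp1/j$. Summing the second equation then gives $n_j=O(j^{-2})$. Each eigenvalue of $A_{i,j}$ now satisfies $\alpha_{j-1}=\alpha_j+\ell\alpha_j^2+O(j^{-3})$. It is therefore either $(\ell j)^{-1}+O(j^{-2}\log j)$ or $O(j^{-2})$. The corresponding spectral projections change by $O(j^{-2})$ in each step. This proves \eqref{eq:lead}. By \eqref{eq:mixed} we have $\pi_ix\cdot\pi_lx\le0$ for all $x$. So $\tr(\pi_i\pi_l)\le0$, and $V_i\perp V_l$.

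Insert \eqref{eq:lead} into the Taylor expansion of the step. The recentering translations are $O(j^{-2})$, because the DeTurck field of the leading term vanishes at $x=0$. So the non-neutral part of $h_j$ is $j^{-2}e_2+O(j^{-3}\log j)$, and the errors in the two equations above are $j^{-3}e_3+O(j^{-4}\log^2j)$. Here $e_2$ and $e_3$ depend only on the $V_i$, and are invariant under $\prod O(V_i)$. Inverting the $V_i$-block and summing, we obtain
\begin{equation}\label{eq:Q}
(\pi_iA_{i,j}|_{V_i})^{-1}=\ell j+c_i\log j+Q_i+o(1)
\end{equation}
with scalars $c_i$. This defines $Q_i$. The other neutral components solve linear recursions whose homogeneous solutions behave like $1$ or $1/j$. These are excluded by \eqref{eq:lead}, so those components are determined up to $o(j^{-2})$.
\end{proof}

Let $V_0$ be the orthogonal complement of $\bigoplus_{i\ge1}V_i$. We call a flow \emph{prepared} if it has charts from $\Sigma$ which satisfy \eqref{eq:lead} strongly with error $O(j^{-3/2})$, and which move by the DeTurck field up to the same error.

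For comparisons with a prepared domain, we define $v_j=\Pi h_j$ through these charts. Let $s_j$ bound the remainder, and put $\delta_j=\|v_j\|+s_j$. Suppose that $\delta_j\le j^{-7/5}$, and remove the $E'$-component after each step. The region $\sqrt r\ge5\log j$ contributes $O(j^{-4}\delta_j)$ to the norm after a step. So Lemma~\ref{lem:step} and Duhamel's formula give
\begin{equation}\label{eq:rec}
v_{j-1}=\Bigl(\Lambda^{\cL}+\frac{\mathsf B}j\Bigr)v_j+O\Bigl(\frac{s_j}j+j^{-21/20}\delta_j\Bigr),\qquad s_{j-1}=\frac{s_j}2+\frac{C\delta_j}j ,
\end{equation}
with a fixed matrix $\mathsf B$. By \eqref{eq:first}, the diagonal block of $\mathsf B$ for the eigenvalue $\lambda$ is $\Lambda^\lambda\beta$. Here $\beta$ is the degree of $u$ in the variables $V_i$ on the modes $u\,g_i$, and $\beta=0$ on the other modes. The \emph{rate} of a mode is $\gamma(j)=\Lambda^{-\lambda j}j^{-\beta}$. We always count $j^{-2}$ and $\Lambda^{-j/2}$ among the rates.

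\begin{lemma}\label{lem:sum}
Suppose \eqref{eq:rec} holds for $j_0\le j\le J$, with $j_0$ large. Let $\gamma\gg\gamma'$ be consecutive rates, and let $v'$ be the part of $v$ whose rates are $o(\gamma)$. Then
$$\delta_j\le C\delta_J\frac{\gamma(j)}{\gamma(J)}+C\|v'_{j_0}\|\frac{\gamma'(j)}{\gamma'(j_0)} .$$
If $\delta_j=O(\gamma(j))$, the component of $v_j/\gamma(j)$ with rate $\gamma$ changes by $O(j^{-1/20})$ between levels $J$ and $j$. If moreover $J=\infty$, then $h_j=\gamma(j)(e+o(1))$ with $e$ of rate $\gamma$, and $e=0$ implies $\delta_j=O(\gamma'(j))$.
\end{lemma}

\begin{proof}
A substitution $v_j\mapsto(1+Z/j)v_j$ removes the blocks of $\mathsf B$ between different eigenvalues. A component $v^a$ with rate $\gamma_a$ then satisfies
$$\frac{v^a_{j-1}}{\gamma_a(j-1)}-\frac{v^a_j}{\gamma_a(j)}=O\Bigl(\frac{s_j/j+j^{-21/20}\delta_j}{\gamma_a(j)}\Bigr).$$
Also $s_j\le2^{j-J}\delta_J+C\sum_{l>j}2^{j-l}\delta_l/l$. Sum the components of $v'$ from $j_0$, and the others from $J$. Let $\omega_j$ be the asserted bound without its constants. The ratio $\omega_j/\gamma_a(j)$ is monotone in the required direction in both cases. Hence
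$$\max\delta_j/\omega_j\le C+Cj_0^{-1/20}\max\delta_j/\omega_j .$$
This is the first assertion. The same sums give the second and, for $J=\infty$, the expansion. If $e=0$, let $J\to\infty$ in the first assertion.
\end{proof}

The top eigenvalue is $1$, and $\beta=0$ there. So the same summation shows that, even if no normalization is made,
\begin{equation}\label{eq:growth}
\delta_j\le C\Lambda^{J-j}\delta_J .
\end{equation}
This holds as long as $\delta_j\le j^{-7/5}$. For solutions of $\Box_Lh=0$ it holds without that restriction.

\section{Construction of the models}\label{sec:models}

Fix a datum. Write $\R^k=V_0\oplus\dots\oplus V_p$, and choose vectors $b_i$ which span $V_0$ and have Gram matrix $G$. By the Perron--Frobenius theorem there are two cases. If $G$ is invertible, then $G^{-1}$ has positive entries. Otherwise the $b_i$ satisfy exactly one relation, and its coefficients are positive.

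Let $T=\Lambda^J$, and let $A_i=(\ell J+c_i\log J+Q_i)^{-1}$ on $V_i$, extended by zero. Here $c_i$ is the constant in \eqref{eq:Q} for $\sph^{m_i}\times V_i$. For $|\theta_i|\le J^{-3/2}$, consider the intersection of quadrics
\begin{equation}\label{eq:quadric}
|y_i|^2=2(m_i-1)Y_i(x),\qquad Y_i=T\bigl(1+\theta_i+u[A_i](x/\sqrt T)\bigr)+b_i\cdot x,
\end{equation}
in $\R^k\times\prod\R^{m_i+1}$. Let $M^J$ be the maximal Ricci flow which starts from it at time $-T$.

\begin{lemma}\label{lem:quadric}
For large $J$, the flows $M^J$ are $\kappa$-flows with $\kappa$ independent of $J$. They exist as long as the curvature stays bounded at one point.
\end{lemma}

\begin{proof}
The normals are $n_i=(-(m_i-1)\nabla Y_i,y_i)$. Their Gram matrix $\mathcal G$ is the sum of $((m_i-1)(m_l-1)G_{il})$ and a diagonal matrix with entries comparable to $|y_i|^2+|A_ix|^2$. If $G$ is singular, the positive relation shows that one of these entries is at least $cT/J$. In both cases the unit normals are uniformly independent.

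The off-diagonal entries of $\mathcal G$ are nonpositive, so $\mathcal G^{-1}$ has nonnegative entries. The defining functions have Hessians $\mathcal H_i\ge0$. By the Gauss equation, $\Rm$ is a positive multiple of $\sum\mathcal G^{il}\mathcal H_i\wedge\mathcal H_l\ge0$.

Let $r=\min|n_i|$. The diagonal terms give $R\ge cr^{-2}$, because $m_i\ge2$. At scale $cr$ the manifold is a graph with small gradient. A partition of unity therefore gives a uniform inequality
$$\|\phi\|_{2n/(n-2)}^2\le C\int(|\nabla\phi|^2+R\phi^2)$$
for $n\ge3$. (For $n=2$ the manifold is a round sphere.) This bounds Perelman's entropy from below on all scales, and noncollapsing follows.

If $G$ is singular, the manifold is compact, and the last assertion follows from (i). Otherwise, moving in a direction $a$ with all $a\cdot b_i>0$ leads from any point, within a uniform distance, to an almost Euclidean ball of any prescribed radius. Pseudolocality and volume comparison then bound the volume of unit balls from below on bounded time intervals. By (i), the flow is immortal.
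\end{proof}

The flows are invariant under $\prod O(m_i+1)$ and under $-1$ on each $V_i$ with $i\ge1$. They are thus warped products $g_B+\sum Y_ig_i$. Since $\Rm\ge0$, each $\sqrt{Y_i}$ is concave along horizontal geodesics.

\begin{lemma}\label{lem:oval}
Let $p=1$ and $b_1=0$. We can choose $\theta_1$ so that the flows $M^J$ are uniformly prepared down to a fixed level, with diameter at most $Cj$ at level $j$. A subsequence converges to a compact $\kappa$-solution which has a run with invariant $Q_1$.
\end{lemma}

\begin{proof}
If $k_1=0$, take the round sphere. Otherwise start a run from $\Sigma$ at level $J$. Initially $h=(\theta_1+u[A_1])g_1+O(J^{-2})$, and the error is tangent to $\R^k$. By symmetry, the only unstable mode is $g_1$. While its coefficient is at most $j^{-3/2}$ in absolute value, the recursion gives $A_j=(\ell j)^{-1}+O(j^{-3/2})$. Each step multiplies the coefficient by $\Lambda$, up to $O(j^{-2})$. So the values of $\theta_1$ for which it leaves this range upward, or downward, form two disjoint nonempty open sets. Choose $\theta_1$ in neither.

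Backward summation shows that the coefficient is $O(j^{-2})$. The proof of Proposition~\ref{prop:Q} now applies, with an additional error $O(2^{j-J}J^{-2})$ in the stable part. It gives \eqref{eq:Q} with error $O(j^{-1}\log^2j)$, uniformly in $J$. At distance $1$ from the central orbit, $\sqrt{Y_1}$ has slope at most $-c/j$. Concavity bounds the diameter, and (i) gives the limit.
\end{proof}

Let $O_i^J\to O_i$ be these flows for $(m_i,Q_i)$, and put
$$P^J=\prod O_i^J\times V_0,\qquad P=\prod O_i\times V_0 .$$
By \eqref{eq:quad}, they satisfy $R\le Cj^2$ at level $j<J$. The steps of a run respect products, up to negligible errors. So $P$ has charts with the expansion of Proposition~\ref{prop:Q} for the data $(V_i,Q_i)$.

\begin{proposition}\label{prop:model}
Use the values $\theta_i$ of Lemma~\ref{lem:oval} in \eqref{eq:quadric}. After translations in time, a subsequence of $M^J$ converges to a prepared, simply connected $\kappa$-solution $M_\cD$. There are comparisons from $P$ to $M_\cD$, equivariant up to negligible errors, with
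\begin{equation}\label{eq:b}
h_j=\Lambda^{-j/2}\Bigl(\sum(b_i\cdot x)g_i+o(1)\Bigr).
\end{equation}
If $\det G=0$, then $M_\cD$ is compact. Otherwise it is a soliton as in Proposition~\ref{prop:rigid}(b).
\end{proposition}

\begin{proof}
We may assume $G\ne0$. At level $J$, a ball of radius $J^3$ in $M^J$ is a normal graph over $P^J$. This gives \eqref{eq:b} at level $J$, and $|h|_4\le J^CT^{-1/2}$.

The first step needs care, since these flows have no past. Both curvatures are at most $CJ$ initially, and so for a time $c/J$. Over this time we use the local construction. Every point under consideration is within $C\sqrt J$ of a region close to $\Sigma$. So afterwards $R\le CJ^2$, by \eqref{eq:quad} and the monotonicity of $(t-t_J)R$. As $\rho\asymp J^2$, the proof of Lemma~\ref{lem:step} applies, with $s=c/J$ in Lemma~\ref{lem:lich}. It loses a factor $J^C$. The weight absorbs this factor where $r\ge J^{1/4}$. Where $r\le2J^{1/4}$ the geometry is bounded, and we linearize directly. Thus \eqref{eq:b} holds at level $J-1$.

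Continue with Lemma~\ref{lem:step}, which applies because $R\le Cj^2$ and $\rho\asymp j^2$. Modes which are odd in some $V_i$, $i\ge1$, are negligible. After each step we also remove the constant modes $g_i$. A translation by $a\in V_0$ changes their coefficients by $\Lambda^{-j/2}(a\cdot b_i+o(|a|))$, and a time shift of the target changes them all equally to leading order. Together these span $\R^p$.

After the first such correction, the translations are $O(1/j)$ and the relative time shifts are $O(\Lambda^{-j/2}/j)$. They change the linear modes by $O(1/j)$ times the other components, plus $O(\delta_j/j^2)$. The other components have smaller eigenvalues. By \eqref{eq:rec} they are $O(\delta_j/j)$, up to a geometrically decaying initial term. So the relative errors in the linear modes are summable, and \eqref{eq:b} persists down to a fixed level $j_0$.

Now undo the translations and time shifts, starting from level $j_0$. This changes $h_j$ by $o(\Lambda^{-j/2})$, and shows that the $M^J$ are uniformly prepared. By (i) we get a complete ancient limit satisfying \eqref{eq:b}.

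Suppose that at level $j$ a ray leaves the central orbit orthogonally, in the direction $e$. By concavity, every $Y_i$ is nondecreasing along it. Hence
\begin{equation}\label{eq:ray}
\pi_ie=o(1),\qquad b_i\cdot e\ge-o(1)\qquad(1\le i\le p).
\end{equation}
If $\det G=0$ no unit vector satisfies this, and the limit is compact.

Let $\det G>0$, and choose $a\in V_0$ with $a\cdot b_i=1$ for all $i$. On $M^J$, evolve a cutoff of the unscaled function $a\cdot x$ by the heat equation from level $J-2$, and call the solution $z$. By \eqref{eq:b} in its strong form, the unscaled tensor $\Ric-\nabla^2z$ initially has weighted norm $o(\Lambda^{-J})$. By \eqref{eq:growth}, $\Ric=\nabla^2z$ in the limit. Thus $R+|\nabla z|^2$ is constant, and the curvature is bounded.

We may average $z$ over the symmetry group. The equation on the spheres then gives $\nabla z\to a$ on the central orbit as $t\to-\infty$. Now $a$ is a positive combination of the $b_i$. By \eqref{eq:ray}, the convex function $z$ increases strictly along every ray from that orbit. So $z$ is proper. This excludes a Euclidean factor, and therefore $\Ric>0$. The bound \eqref{eq:log} is inherited from $P$.

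Finally, in the universal cover all lifts of the base worldline stay within $C\sqrt{|t|}$ of the centers. The charts from $\Sigma$ lift to disjoint regions whose rescaled radii tend to infinity. So the cover is trivial.
\end{proof}

Every isometry of $\Sigma$ which preserves $(V_i,Q_i,b_i)$ acts on the quadrics, and hence on $M_\cD$. We make identical choices for identical data, so the same holds for products of models.

\begin{lemma}\label{lem:inv}
A product of models and compact symmetric spaces determines its numbers $m_i$, its matrices $Q_i$ and its Gram matrix, up to reordering and conjugation.
\end{lemma}

\begin{proof}
The isometry group is compact, since it preserves the tips of the soliton factors. It therefore acts faithfully on a blow-down $\Sigma$. The group $\prod\operatorname{Isom}_0(N_i)$ is the identity component of the subgroup which acts trivially on $\R^k$. So the functions $Y_i$ are intrinsic. By \eqref{eq:b},
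$$\sum_{i,l}a_ia_lG_{il}=\lim_{j\to\infty}\ \min_{B_{t_j}(o,\sqrt{|t_j|})}\Bigl|\sum_ia_i\nabla Y_i\Bigr|^2 .$$
Every base worldline $o$ has $x=o(1)$. By the proof of Proposition~\ref{prop:Q}, the Hessian of $Y_i$ on the base has exactly $k_i$ eigenvalues of order $1/j$ at $o$. They are the eigenvalues of $-\frac12(\ell j+c_i\log j+c_i'+Q_i+o(1))^{-1}$, where $c_i$ and $c_i'$ depend only on $m_i$ and $k_i$. This determines $Q_i$.
\end{proof}

\section{Comparison with the models}\label{sec:compare}

Let $M$ be a simply connected $n$-dimensional $\kappa$-solution with $\Rm>0$, and let $(V_i,Q_i)$ be given by Proposition~\ref{prop:Q}. Form $P=\prod O_i\times V_0$, taking $O_i=N_i$ when $V_i=0$. The data are $\Gamma$-invariant, so $\Gamma$ acts on $P$.

In a \emph{run from $P$} we make three normalizations after each step. We remove the $E'$-component. We recenter in $V_0^\Gamma$, which is done by an isometry of $P$. We also remove the modes $(a\cdot x)g_i$ with $a\in V_i$, by a translation of the chart cut off at $\sqrt r=5\log j$. This is possible, since translation by $a\in V_i$ changes $h$ by
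$$-\frac{a\cdot x}{2\ell j}\,g_i+O(j^{-3/2}|a|).$$
The translations needed after a step are $O(\delta_j)$. So \eqref{eq:rec} holds for the remaining modes. Among these, $\beta=0$ whenever $\lambda>0$.

\begin{proposition}\label{prop:b}
If $P/\Gamma$ is tame, there is an infinite run from $P$ to $M$ satisfying \eqref{eq:b}. The vectors $b_i$ lie in $V_0$, vanish on the nonspherical factors, and satisfy $b_i\cdot b_l\le0$ for $i\ne l$.
\end{proposition}

\begin{proof}
Composing the charts of $P$ and $M$ gives comparisons of size $o(J^{-2})$. Normalize them and start a run at level $J$.

We claim that it continues to a fixed level. Suppose $\delta_j\le j^{-7/5}$ so far. Apply Lemma~\ref{lem:slice} to the chart of $M$ and to the chart obtained through $P$. It shows that $v_j$ is, up to $O(j^{-3/2})$, the difference between the leading term of \eqref{eq:lead} and its pullback by an isometry. The linear modes along the $V_i$ vanish, so this isometry translates these directions by $O(j^{-1/2})$. The unstable part of $v_j$ is therefore $O(j^{-3/2})$, and the base worldline stays near the central orbit. Lemma~\ref{lem:sum}, with $\gamma=j^{-2}$, improves our bound to $\delta_j\le Cj^{-3/2}$. This proves the claim.

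Let $J\to\infty$. By Lemma~\ref{lem:sum}, the limiting run decays exponentially. There are no standard modes with $0<\lambda<\frac12$. So repeated use of Lemmas~\ref{lem:sum} and~\ref{lem:standard} gives \eqref{eq:b}, with $b_i\perp V_i$, and with $b_i=0$ on the nonspherical factors.

Put $\delta=\Lambda^{-j/2}$, and apply \eqref{eq:mixed} over a point $x\in V_l$ with $l\ne i$. There
$$\mathbf H_i=-\frac{m_i}2\,\delta\,(b_i+o(1)),\qquad\mathbf H_l=\frac{m_l}{4\ell j}(x+o(1)),$$
and the other terms are $O(\delta^2)$. Thus $b_i\cdot x\ge0$ for all $x\in V_l$, and so $b_i\in V_0$. Over $x=0$ the first formula holds for both indices, and the other terms are $o(\delta^2)$. Hence $b_i\cdot b_l\le0$.
\end{proof}

Decompose the Gram matrix of the $b_i$, for the spherical factors, into indecomposable blocks. Let $\bar M$ be the product of the corresponding models, the nonspherical $N_i$, and the orthogonal complement of the $b_i$ in $V_0$. Again $\Gamma$ acts on $\bar M$.

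\begin{proposition}\label{prop:unique}
If $P/\Gamma$ and $\bar M/\Gamma$ are tame, the latter also after time translations of its factors, then $M$ is a time translate of a model.
\end{proposition}

\begin{proof}
Let $F_j$ be the run of Proposition~\ref{prop:b}. Start runs from $P$ to $\bar M$ with the comparisons of Proposition~\ref{prop:model}, and pass to a limit as above. By Lemma~\ref{lem:sum} we get an infinite run $\bar F_j$ satisfying \eqref{eq:b} with the same $b_i$. It is equivariant up to negligible errors.

We study $d_j=h_j-\bar h_j=o(\Lambda^{-j/2})$. By Lemma~\ref{lem:step} it satisfies \eqref{eq:rec}, apart from the effect of recentering. Let $\xi_j$ be the distance from $F_j^{-1}(o)$ to the central orbit of $P$. It is bounded, and $\xi_{j-1}\ge\Lambda^{1/3}\xi_j-C\delta_j$. So $\xi_j\le C\Lambda^{-j/3}$. The two recentering translations differ by $O(\|d_j\|+\Lambda^{-j/2}\xi_j)$, up to a negligible error. This adds an error $O(\Lambda^{-4j/3})$ to \eqref{eq:rec}, which decays faster than all the rates.

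Apply Lemma~\ref{lem:sum} to $d_j$, and Lemma~\ref{lem:standard} to the comparisons $F_j\bar F_j^{-1}$. There are no standard modes with $\frac12<\lambda<1$. Hence
$$d_j=\Lambda^{-j}\Bigl(\sum\alpha_ig_i+o(1)\Bigr).$$
In the unscaled metric, the image of the base worldline of $\bar M$ under $F_j\bar F_j^{-1}$ moves by $O(\Lambda^{-j/3})$ in each step. So these images stay in a compact subset of $M$.

We can write $\alpha_i=a\cdot b_i+\sigma_i$, where $a\in V_0$, the number $\sigma_i$ vanishes on the soliton factors of $\bar M$, and $\sigma_i$ is constant on each compact factor. By averaging we choose these $\Gamma$-invariantly. Compose $F_J$ with the unscaled translation by $-a$, and translate each compact factor of $\bar M$ in time by $-\sigma_i$. This cancels the leading term. We obtain comparisons from $\bar M/\Gamma$ to $M$ of size $o(\Lambda^{-J})$ at level $J$.

Continue them by Lemma~\ref{lem:step}, without normalization. By \eqref{eq:growth}, their size at a fixed level $j_0$ tends to zero as $J\to\infty$, and the images of the base worldline stay bounded. In the limit we get an isometry from $\bar M/\Gamma$ to $M$ at time $t_{j_0}$. It is an isometry of flows by \cite{CZ06,Kot10}. Since $M$ is simply connected, $\Gamma$ is trivial. Since $\Rm>0$, the product $\bar M$ consists of a single model.
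\end{proof}

\section{Noncompact \texorpdfstring{$\kappa$}{kappa}-solutions}\label{sec:noncompact}

We first record which flows are already known to be tame.

\begin{lemma}\label{lem:tame}
Let $D$ be $n$-dimensional, and either a soliton model or a product of ancient $\kappa$-flows of smaller dimension. Then every finite quotient of $D$ is tame.
\end{lemma}

\begin{proof}
An eternal limit of a product is a product of eternal flows of smaller dimension. By (iv) and the inductive hypothesis, it is a product of soliton models and a Euclidean space. A limit of a quotient of a soliton model is flat, or is a quotient of a rescaled copy of the soliton, or splits off a line. In every case Proposition~\ref{prop:rigid} applies.
\end{proof}

\begin{theorem}\label{thm:noncompact}
Every noncompact $n$-dimensional $\kappa$-solution $M$ with $\Rm>0$ is a soliton model. Consequently, every $n$-dimensional eternal quotient is rigid.
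\end{theorem}

\begin{proof}
At level $j$, take the convex Busemann function of a ray from $o$, and approximate it by a smooth convex function $\varphi_j$. A subsequence converges on $\Sigma$ to a nonconstant convex function $\varphi$ of $x$. The gradients converge at the points where $\varphi$ is differentiable.

Integrate the Laplacian of $\varphi_j$ over a fiber $N_i$ with mean curvature vector $\mathbf H_i$. Convexity gives $\int\langle\mathbf H_i,\nabla\varphi_j\rangle\le0$. By \eqref{eq:lead}, $\pi_ix\cdot\nabla\varphi\le0$. As $\varphi$ is convex, it is constant along $V_i$. So $V_0\ne0$, and $P/\Gamma$ is tame by Lemma~\ref{lem:tame}.

Proposition~\ref{prop:b} now applies. The same inequality over points of $V_0$ gives a nonzero vector $a\in V_0$ with $a\cdot b_i\ge0$ for all $i$. Thus $\bar M$ is not a single compact model. By Lemma~\ref{lem:tame} and Proposition~\ref{prop:unique}, $M$ is a model. It is a soliton, since it is noncompact.

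By (iv), every eternal flow of dimension $n$ is now a product of soliton models and a Euclidean space. Its quotients are rigid by Proposition~\ref{prop:rigid}.
\end{proof}

\section{Compact \texorpdfstring{$\kappa$}{kappa}-solutions}\label{sec:compact}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:full}]
By Theorem~\ref{thm:noncompact}, every quotient of dimension $n$ is tame. So Propositions~\ref{prop:b} and~\ref{prop:unique} apply to any compact simply connected $\kappa$-solution with $\Rm>0$, and show that it is a time translate of a model. Existence is Proposition~\ref{prop:model}. Different data give different flows by Lemma~\ref{lem:inv}.

It remains to see that an $n$-dimensional model has $\Rm>0$. It has no Euclidean factor, and the compact factors of its shrinker are spheres. If $\Rm$ were not positive, then by (iv) and the inductive hypothesis the model would be a nontrivial product of models. By Lemma~\ref{lem:inv} its matrix $G$ would be decomposable, contrary to the definition of a datum.

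This completes the induction and proves Theorem~\ref{thm:main}. Theorem~\ref{thm:full} follows from it and (iv).
\end{proof}

\end{document}
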